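\documentclass[12pt, leqno]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand\bA{{\mathbb A}}
\newcommand\bF{{\mathbb F}}
\newcommand\bG{{\mathbb G}}
\newcommand\bP{{\mathbb P}}
\newcommand\bZ{{\mathbb Z}}
\newcommand\cC{{\mathcal C}}
\newcommand\cO{{\mathcal O}}
\newcommand\cW{{\mathcal W}}
\newcommand\fm{{\mathfrak m}}
\newcommand\sG{{\mathsf G}}
\DeclareMathOperator\Aut{Aut}
\DeclareMathOperator\Ext{Ext}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\Ker{Ker}
\DeclareMathOperator\Pic{Pic}
\DeclareMathOperator\Spec{Spec}
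\DeclareMathOperator\res{res}

\numberwithin{equation}{subsection}

\title[Rationality of algebraic groups]
{Rationality of algebraic groups\\ over imperfect fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $k$ be a field of characteristic $p>0$. When $k$ is separably
closed, we show that all separably unirational algebraic $k$-groups
are rational if and only if $[k:k^p]\leq p$. When $[k:k^p]=p$, we
classify the separably unirational wound commutative groups by filtered
Galois modules, and all unirational commutative groups up to stable
birational equivalence. This extends results of Chevalley,
Voskresenski\u{\i}, Colliot-Th\'el\`ene and Sansuc to the groups which
are specific to imperfect fields.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a field of characteristic $p>0$, with separable closure
$k_s$ and Galois group $\Gamma$. Let $\cC$ be the abelian category of
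commutative algebraic $k$-groups. If $k$ is perfect, a smooth connected
affine object of $\cC$ is the product of a torus and a split unipotent
group, so its birational geometry is governed by a $\Gamma$-lattice.
In particular, flasque resolutions classify tori up to stable
birational equivalence and compute their $R$-equivalence classes
(see \cite{Vo,CTS}). If $k$ is algebraically closed, then every smooth
connected affine algebraic group is a rational variety, by a theorem
of Chevalley \cite{Ch}.

Over an imperfect field there are also wound unipotent groups, and
commutative pseudo-reductive groups which are not tori. Brion found the
homological dimension of several isogeny categories of $\cC$ over any
field, by showing that they do not change under purely inseparable
extensions (see \cite{Br2}). These quotients therefore erase the
effects of imperfection, and they leave open the structure of $\cC$
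itself (see the introduction of \cite{Br1}, and \cite[\S 9]{To}).

In this paper we invert no isogenies. We extend the theory of tori to
all unirational objects of $\cC$ when $[k:k^p]=p$; this covers the local
and global fields of characteristic $p$. As a consequence, we find the
exact range in which Chevalley's theorem survives:

\begin{thmA}
Assume that $k$ is separably closed.
\begin{enumerate}
\item[{\rm (i)}] If $[k:k^p]\leq p$, then every separably unirational
algebraic $k$-group, commutative or not, is rational.
\item[{\rm (ii)}] If $[k:k^p]>p$, then some separably unirational
commutative unipotent $k$-group is not retract rational.
\end{enumerate}
\end{thmA}

Now assume that $[k:k^p]=p$. Call an object of $\cC$ \emph{wound} if it
contains no $\bG_a$, and let $\cW$ be the category of wound unirational
objects of $\cC$. As a variety, any unirational commutative group is the
product of an object of $\cW$ and an affine space. Set
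\[ k_n:=k^{1/p^n},\qquad P_n:=R_{k_n/k}(\bG_m),\qquad
X_n(G):=\Hom_{k_s}(P_n,G), \]
where $R_{k_n/k}$ is the Weil restriction. The norms $P_{n+1}\to P_n$
give inclusions $X_0(G)\subset X_1(G)\subset\cdots$, with union $X(G)$.

We call a \emph{gauge} a finitely generated discrete $\Gamma$-module $M$
with an exhaustive filtration $M_0\subset M_1\subset\cdots$ by
submodules, such that $M_0$ is torsion-free and $pM_{n+1}\subset M_n$ for
all $n$. (The name is borrowed from \cite{FJ}.) Morphisms of gauges are
the equivariant maps which preserve the filtrations.

\begin{thmB}
Assume that $[k:k^p]=p$. Then $G\mapsto X(G)$ is an equivalence from the
category of separably unirational objects of $\cW$ to the category of
gauges. Every $G\in\cW$ is canonically the quotient of a separably
unirational group with the same gauge, by a subgroup having no non-zero
$k_s$-point.
\end{thmB}

Tori correspond to the gauges with $M=M_0$. We call
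\emph{quasi-trivial} the groups $R_{A/k}(\bG_m)$, where $A$ is a finite
product of finite field extensions of $k$, separable or not. An object
$S\in\cC$, possibly non-smooth, is \emph{flasque} if
$\Ext^1_{\cC}(Q,S)=0$ for all quasi-trivial $Q$. Two objects $S,S'$ are
\emph{similar} if $S\times Q\cong S'\times Q'$ for some quasi-trivial
$Q,Q'$.

\begin{thmC}
Assume that $[k:k^p]=p$. Every $G\in\cW$ lies in an exact sequence
$0\to S_G\to P\to G\to 0$, with $P$ quasi-trivial and $S_G$ flasque.
\begin{enumerate}
\item[{\rm (i)}] Two groups $G,H\in\cW$ are stably birational if and
only if $S_G$ and $S_H$ are similar.
\item[{\rm (ii)}] $G$ is retract rational if and only if $S_G$ is a
direct factor of a quasi-trivial group.
\item[{\rm (iii)}] $G(F)/R\cong H^1(F,S_G)$ for every separable field
extension $F/k$. If $k$ is a local or global field, then $G(k)/R$ is
finite.
\end{enumerate}
\end{thmC}

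Unlike those of tori, the stable birational classes in $\cW$ can vary
in continuous families, even over a separably closed field
(Example \ref{ex:moduli}). When $[k:k^p]>p$ we prove only
Theorem A (ii), and obtain no classification.

The groups $P_n/\bG_m$ were studied by Oesterl\'e \cite{Oe}, and the
link between unirational groups and generalized Jacobians appears in
\cite[10.3]{BLR} and \cite{Ac}. The closest earlier results are those of
Rosengarten and of Overkamp and Suzuki. For $[k:k^p]=p$, Rosengarten
showed that pointed morphisms from unirational groups to wound solvable
groups are homomorphisms, and that wound unirational solvable groups are
commutative \cite[Thms.~1.4, 1.5]{Ro2}. Overkamp and Suzuki classified
the unipotent objects of $\cW$ up to relative perfection, by finite
$p$-primary $\Gamma$-modules \cite[Thm.~1.3]{OS}. Their module
corresponds to $X(G)$ without its filtration. It does not determine the
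birational type of $G$: all the groups of Example \ref{ex:moduli} have
$X(G)=\bZ/p\bZ$. We give direct proofs of what we need from these works.

Our approach rests on two facts. First, a rational map from a smooth
variety to $G\in\cW$ has a \emph{residue} along each divisor, and this
residue is a homomorphism from a quasi-trivial group. It replaces the
use of smooth compactifications in the theory of tori. Second, every
gauge has a free resolution of length one over $k_s$.

Section \ref{sec:prel} computes the $k_s$-points of objects of $\cW$
and constructs residues. In Section \ref{sec:bir} we prove Theorem B
(Theorem \ref{thm:gauge}), Theorem A (i) (Theorem \ref{thm:rat}),
Theorem C (Proposition \ref{prop:flasque}, Theorems \ref{thm:stable}
and \ref{thm:R}), and finally Theorem A (ii) (Theorem \ref{thm:counter}).

\section{Preliminaries on wound groups}
\label{sec:prel}

\subsection{Rational curves and quasi-trivial groups}

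In this subsection $k$ is any infinite field of characteristic $p$.
Algebraic groups are group schemes of finite type, and are commutative
unless stated otherwise. Cohomology is fppf cohomology.

A variety is \emph{separably unirational} if it receives a dominant,
generically smooth morphism from an open subset of an affine space. It
is \emph{retract rational} if the inclusion of some dense open subset
factors through an open subset of an affine space. Rational varieties
are stably rational, hence retract rational, hence separably
unirational. A unirational group is smooth, connected and affine.

We recall some facts from \cite[App.~B]{CGP}. Quotients of split
unipotent groups are split. So a homomorphism from such a group to a
wound group is zero, and extensions of wound groups are wound. A smooth
connected affine group $G$ has a largest split unipotent subgroup, whose
formation commutes with separable field extensions. The quotient is
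wound, and the variety $G$ is the product of this quotient and an affine
space. A split unipotent group killed by $p$ is a vector group.

For a closed point $z$ of $\bA^1$, let $\theta_z\in k(z)$ be the class of
the coordinate.

\begin{lemma}\label{lem:curves}
Let $G$ be a smooth wound group, $Z$ a finite set of closed points of
$\bA^1$, and $f:\bA^1\setminus Z\to G$ a morphism. Then there are
$g\in G(k)$ and homomorphisms $x_z:R_{k(z)/k}(\bG_m)\to G$ such that
\[ f(y)=g+\textstyle\sum_{z\in Z}x_z(y-\theta_z). \]
In particular, every morphism $\bA^N\to G$ is constant.
\end{lemma}

\begin{proof}
By the theorem of Rosenlicht and Serre \cite[Ch.~V]{Se}, a translate of
$f$ factors through a homomorphism $J_{\fm}\to G$. Here
$J_{\fm}=R_{\fm/k}(\bG_m)/\bG_m$ is the generalized Jacobian of $\bP^1$
for some modulus $\fm$ with support $Z\cup\{\infty\}$. The homomorphism
is unique, since the curve generates $J_{\fm}$; so it descends from
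$\bar k$ to $k$. The kernel of $J_{\fm}\to J_{\fm_{\rm red}}$ is an
iterated extension of vector groups, hence is sent to zero. Finally,
$J_{\fm_{\rm red}}=\prod_{z\in Z}R_{k(z)/k}(\bG_m)$, and the curve maps to
it by a translate of $y\mapsto(y-\theta_z)_z$.
\end{proof}

\begin{lemma}\label{lem:qt}
Let $Q=R_{A/k}(\bG_m)$ be quasi-trivial.
\begin{enumerate}
\item[{\rm (i)}] $H^1(Y,Q)=0$ if $Y$ is the spectrum of a field or an
open subset of an affine space.
\item[{\rm (ii)}] $\Ext^1_{\cC}(Q',Q)=0$ for every quasi-trivial $Q'$.
\item[{\rm (iii)}] Every homomorphism from a unipotent group to $Q$ is
zero. In particular, $Q\in\cW$.
\item[{\rm (iv)}] If $Q\subset G$ and $G\in\cW$, then $G/Q\in\cW$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We have $H^1(Y,Q)=\Pic(Y_A)$.

(ii) As $Q'$ is open in an affine space, any extension has a section
which is a pointed morphism of schemes. Its cocycle is a unit on
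$(Q'\times Q')_A$, equal to $1$ on both axes. It is trivial by
Rosenlicht's lemma on the units of a product.

(iii) We have $\Hom(U,Q)=\Hom_A(U_A,\bG_m)=0$ for $U$ unipotent.

(iv) By (i), a morphism $\bA^1\to G/Q$ lifts to $G$. So it is constant.
\end{proof}

\emph{From here to the end of Subsection \ref{subsec:R}, we assume that
$[k:k^p]=p$.} We fix $t\in k\setminus k^p$. A field extension $F/k$ is
separable if and only if $t\notin F^p$. The finite purely inseparable
extensions of $k$ are the $k_n$.

\subsection{The Cartier operator}

In this subsection and the next, $k$ is separably closed. Thus a
morphism from a smooth variety is determined by its effect on
$k$-points.

Given a finite-dimensional vector space $E$ over $k^{p^n}$, let $E^{[n]}$
be the vector group with $E^{[n]}(k)=E$, where $c\in k$ acts by $c^{p^n}$.
For $m>n$, the identity of $E$ is induced by a surjective homomorphism
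$E^{[m]}\to E^{[n]}$ with zero differential. On each line of $E$, it reads
$(y_i)\mapsto\sum_{0\leq i<p^{m-n}}t^iy_i^{p^{m-n}}$.

Let $\Omega:=k\,dt$ be the space of absolute differentials of $k$, and
$C:\Omega\to\Omega$ the Cartier operator. It is additive and surjective,
and $C(c^p\omega)=c\,C(\omega)$. By Cartier's theorem, $d\log$ identifies
$k^\times/k^{\times p}$ with $\nu:=\Ker(1-C)$.

The operator $C$ is a linear map $\Omega^{[m+1]}\to\Omega^{[m]}$, and the
Frobenius of $k$ is a linear map $k^{[m]}\to k^{[m+1]}$. Hence any map
$E\to E'$ built from these and from linear maps, by sums and
compositions, is induced by a homomorphism $E^{[m]}\to E'^{[n]}$, for any
given $n$ and all large $m$.

Using $a\mapsto a^{p^n}$, we identify $P_n$ with the group of units of
$k^{[n]}$, so that $P_n(k)=k^\times$. The norm $P_{n+1}\to P_n$ then induces
the identity of $k^\times$, and the inclusion $P_n\subset P_{n+1}$ induces
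the $p$th power. For $n\geq1$, set $V_n:=P_n/P_{n-1}$. There is an exact
sequence
\begin{equation}\label{eqn:V}
0\longrightarrow V_n\stackrel{d\log}{\longrightarrow}\Omega^{[n]}
\stackrel{1-C}{\longrightarrow}\Omega^{[n-1]}\longrightarrow0
\end{equation}
(compare \cite[Ch.~VI]{Oe}). Indeed, $d\log:P_n\to\Omega^{[n]}$ has
scheme-theoretic kernel $P_{n-1}$. The homomorphism $1-C$ has surjective
differential, so its kernel is smooth; and this kernel has the same
$k$-points as $V_n$.

\begin{lemma}\label{lem:inj}
Let $U$ be a wound group and $\varphi:V_n^m\to U$ a homomorphism. Assume
that $\varphi(w)=0$ for some $w=(w_1,\dots,w_m)\in\nu^m$ whose entries are
linearly independent over $\bF_p$. Then $\varphi=0$.
\end{lemma}

\begin{proof}
We claim that the $w_i$ are linearly independent over $k^{p^j}$ for large
$j$. Let $\rho_j:=\{c\in k^m:\sum c_i^{p^j}w_i=0\}$. Applying $C$ gives
$\rho_{j+1}\subset\rho_j$. So these subspaces are eventually equal to
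some $\rho$, which is stable under $(c_i)\mapsto(c_i^p)$. If $\rho\neq0$,
take a non-zero vector of minimal support with one coordinate equal to
$1$. It is fixed by this map, so it gives a relation over $\bF_p$. This
proves the claim.

Fix such a $j$. The pairing $(c,\omega)\mapsto C^j(c\omega)$ on
$k\times\Omega$ is $k^{p^j}$-bilinear and perfect. Hence the map
\[ \beta:k\longrightarrow\Omega^m,\qquad c\longmapsto C^j(cw) \]
is surjective. As $C(c^pw)=cw$, we have
$(1-C)\beta(c)=C^{j+1}((c^p-c)w)$. So $\beta^{-1}(\nu^m)=\wp^{-1}(H)$,
where $\wp(c):=c^p-c$ and $H:=\{h\in k: C^{j+1}(hw)=0\}$.

Let $e:=n+j$. Then $\wp$ is an \'etale isogeny of $k^{[e]}$ with kernel
$\bF_p$, and $H^{[e]}$ is a vector subgroup of $k^{[e]}$. The smooth group
$B:=\wp^{-1}(H^{[e]})$ is sent to $V_n^m$ by the linear map
$\beta:k^{[e]}\to(\Omega^{[n]})^m$, and $\beta(B(k))=\nu^m$. Since
$\beta(1)=w$, the homomorphism $\varphi\beta$ factors through
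$B/\bF_p=H^{[e]}$. As $U$ is wound, $\varphi\beta=0$. Hence $\varphi=0$.
\end{proof}

The second assertion below is a form of Rosengarten's ``permawound''
property (see \cite{Ro1}).

\begin{lemma}\label{lem:surj}
Let $U$ be a wound group and $\varphi:V_n\to U$ a homomorphism with image
$U'$. Then $U'(k)=\varphi(\nu)$, and $U/U'$ is wound.
\end{lemma}

\begin{proof}
Let $U'\subset E\subset U$ be a subgroup such that $E/U'$ is $0$ or
$\bG_a$. Multiplication by $p$ on $E$ factors through a homomorphism
$E/U'\to U'$, so it is zero. Pushing out \eqref{eqn:V} along $V_n\to E$
yields
\[ 0\longrightarrow E\longrightarrow E_1\stackrel{q}{\longrightarrow}
\Omega^{[n-1]}\longrightarrow0 \]
and a homomorphism $\pi:\Omega^{[n]}\to E_1$. It extends $\varphi$,
satisfies $q\pi=1-C$, and has cokernel $E/U'$. So $E_1$ is split
unipotent and killed by $p$, and we may write $E_1=\bG_a^d$.

It suffices to show that $\pi(\Omega)=k^d$. For then $E=U'$, and any
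$u\in U'(k)$ equals $\pi(\omega)$ with $(1-C)\omega=q(u)=0$.

On $k$-points, $q(a)=\sum_{i,l}a_i^{p^l}\omega_{il}$, a finite sum with
$\omega_{il}\in\Omega$. Let
\[ H_j:=\{a\in k^d:\ C^j(a_i^{p^l}\omega_{il})=0\text{ for all }i,l\}. \]
Each of these conditions is a $p^l$-semilinear form on $(k^d)^{[j]}$, so
its kernel has codimension at most $p^l$. Hence $H_j$ is a
$k^{p^j}$-subspace whose codimension is bounded independently of $j$.

For $a\in H_j$, the element $\omega(a):=\sum_{s<j}C^s(q(a))$ satisfies
$(1-C)\omega(a)=q(a)$. Thus $a-\pi(\omega(a))\in E(k)$. This map is
induced by a homomorphism $H_j^{[m]}\to E$ for large $m$, so it is zero.
Therefore $H_j\subset\pi(\Omega)$ for all $j$.

We deduce that $\pi(\Omega)$ is Zariski dense in $(k^d)^{[e]}$ for every
$e$. Otherwise, some non-zero additive polynomial on $(k^d)^{[e]}$
vanishes on all the $H_j$. Since $H_j$ is a vector space over $k^{p^j}$,
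so do its homogeneous components. Hence the $H_j$, for $j\geq e$, lie in a
proper $k^{p^e}$-subspace of $k^d$. Such a subspace has codimension at
least $p^{j-e}$ over $k^{p^j}$, a contradiction for large $j$.

Let $R_e$ be the Weil restriction along the $e$th power of the Frobenius
of $k$. Then $R_e(E_1)=(k^d)^{[e]}$, and we have shown that $R_e(\pi)$ is
surjective. Let $a\in k^d$ and $Z:=\pi^{-1}(a)$. Then $R_e(Z)$ is
non-empty, so $Z$ has a point with values in
\[ \bar k\otimes_{k^{p^e}}k=\bar k[\tau]/(\tau^{p^e}),\qquad
\tau=1\otimes t-t\otimes1, \]
where $k$ acts through the second factor. The inverse limit of these
$k$-algebras is $\bar k[[\tau]]$, with $t\mapsto t+\tau$. By Greenberg's
theorem \cite{Gr}, a scheme of finite type over a complete discrete
valuation ring has a point if it has one modulo every power of the
maximal ideal. So $Z$ has a point in $\bar k((\tau))$. This field is
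separable over $k$, as $t+\tau$ is not a $p$th power. Hence
$Z(k)\neq\emptyset$.
\end{proof}

\subsection{Cocharacters and rational points}

We view $X_n(G)=\Hom(P_n,G)$ as a subgroup of $\Hom(k^\times,G(k))$. Then
$X_n(G)\subset X_{n+1}(G)$ and $pX_{n+1}(G)\subset X_n(G)$. Over $\bar k$, the
characters of $P_n$ are the powers of the tautological one. So any
homomorphism $P_n\to P_m$ is a power map, and
\begin{equation}\label{eqn:XP}
X(P_m)=\bZ,\qquad X_n(P_m)=p^{\max(m-n,0)}\bZ.
\end{equation}
Evaluation defines a map $\mu:X(G)\otimes k^\times\to G(k)$. For unipotent
groups, the next result can also be deduced from \cite[Thm.~1.3]{OS}.

\begin{proposition}\label{prop:points}
Let $G\in\cW$, with maximal torus $T$. Then $X_0(G)$ is the cocharacter
lattice of $T$, the quotient $X(G)/X_0(G)$ is a finite $p$-group, and
$\mu$ is an isomorphism.
\end{proposition}

\begin{proof}
First let $G=U$ be unipotent. Then $X_0(U)=0$, and $X:=X(U)$ is killed by
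a power of $p$. As $k^\times$ has no $p$-torsion, tensoring with it is
exact on $p$-primary groups. So the $p$-torsion of $X\otimes k^\times$ is
$X[p]\otimes\nu$.

If $\mu$ is not injective, it therefore kills some $\sum x_i\otimes w_i$,
where the $x_i\in X[p]$ are non-zero and the $w_i\in\nu$ are linearly
independent. For large $n$, each $x_i$ factors through $V_n$, since its
restriction to $P_{n-1}$ is $px_i$. This contradicts Lemma \ref{lem:inj}.
Thus $\mu$ is injective.

For a finite subgroup $N\subset X$, let $U_N\subset U$ be the smooth
connected subgroup generated by the images of the elements of $N$. We
show that $U_N(k)=\mu(N\otimes k^\times)$, by induction on $\dim U$. We may
assume that $N$ contains an element $x$ of order $p$; let $U'$ be its
image. By Lemma \ref{lem:surj}, $U/U'\in\cW$ and
$U'(k)=x(k^\times)$. The assertion for $U/U'$ and the image of $N$
then implies it for $U$ and $N$.

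Since $\mu$ is injective, $U_N$ increases strictly with $N$. So a chain of
finite subgroups of $X$ has length at most $\dim U$, and $X$ is finite.
Take a dominant morphism from an open subset of an affine space to $U$.
Applying Lemma \ref{lem:curves} to its restrictions to lines shows that
the image of $\mu$ is dense. Hence $U_X=U$, and $\mu$ is surjective.

In general, $U:=G/T$ is unipotent and lies in $\cW$, and the sequences
$0\to X_n(T)\to X_n(G)\to X_n(U)\to0$ are exact (Lemma \ref{lem:qt}).
The result holds for $T$ and $U$, so it holds for $G$ by a diagram chase.
\end{proof}

\subsection{Residues}

We start with curves. A rational function on $Y_{k_n}$, for a variety
$Y$, will be viewed as a rational map from $Y$ to $P_n$ if it is non-zero.

\begin{lemma}\label{lem:local}
Assume that $k=k_s$. Let $Y$ be a smooth curve, $z$ a closed point with
residue field $k_n$, and $\pi$ a uniformizer of $Y_{k_n}$ at the point
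above $z$. For any rational map $f$ from $Y$ to $G\in\cW$, there is a
unique $x\in X_n(G)$ such that $f-x\circ\pi$ is defined at $z$.
\end{lemma}

\begin{proof}
The statement does not depend on the choice of $\pi$. Shrink $Y$ so that
$f$ is defined outside $z$, and let $\bar Y$ be its regular completion. By
weak approximation, there is a finite morphism $\rho:\bar Y\to\bP^1$ which
sends $\bar Y\setminus Y$ to $\infty$, is \'etale at $z$, and maps $z$ to a
point $z_0\in\bA^1$ with residue field $k_n$. (If $n\geq1$, \'etaleness
holds as soon as $\rho(z)$ generates $k_n$.) We take
$\pi=\rho-\theta_{z_0}$.

Let $f'$ be the sum of the conjugates of $f$ over $k(\bP^1)$. Let $\cO$ be
the henselization of $\bA^1$ at $z_0$. Over $\Spec\cO$, the cover $\rho$
is the disjoint union of a section through $z$ and a finite scheme on
which $f$ is defined. The conjugates of $f$ given by the second part are
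integral over $\cO$. Their sum lies in $G(\cO)$, because $G$ is affine
and $\cO$ is normal. So $f-f'\circ\rho$ is defined at $z$, and the
existence of $x$ follows from Lemma \ref{lem:curves} applied to $f'$.

If $x\circ\pi$ is defined at $z$, then $y\mapsto x(y-\theta_{z_0})$ is defined
on all of $\bA^1$, hence constant. The quotients
$(y-\theta_{z_0})/(y'-\theta_{z_0})$ generate $P_n$, so $x=0$.
\end{proof}

We now drop the assumption that $k$ is separably closed. Let $D$ be a
prime divisor in a smooth variety $Y$. Denote by $k_D$ the algebraic
closure of $k$ in $k(D)$, and set $Q_D:=R_{k_D/k}(\bG_m)$. The inclusion
$k_D\subset k(D)$ defines a prime divisor $D_1\subset Y_{k_D}$, which maps
birationally to $D$. An \emph{equation} of $D$ is a rational map $\pi_D$
from $Y$ to $Q_D$ which, as a function on $Y_{k_D}$, has order $1$ along
$D_1$ and order $0$ along the other divisors above $D$.

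\begin{proposition}\label{prop:res}
For any rational map $f$ from $Y$ to $G\in\cW$, there is a unique
homomorphism $\res_D(f):Q_D\to G$ such that $f-\res_D(f)\circ\pi_D$ is
defined at the generic point of $D$.
\end{proposition}

\begin{proof}
Over $k_s$, the divisor $D$ splits into components $D^\iota$, and $Q_D$
becomes the product of the $Q_{D^\iota}$. The components of $\pi_D$ are
equations of the $D^\iota$, each one being a unit along the others. By
uniqueness and Galois descent, we may thus assume that $k=k_s$. Then
$k_D=k_n$ for some $n$.

As $k_{n+1}\not\subset k(D)$, the field $k(D)$ is separable over $k_n$.
Shrinking $Y$, we may assume that $Y$ is affine, $D$ is smooth over
$k_n$, the function $\pi:=\pi_D$ generates the ideal of $D_1$, and $f$ is
defined outside $D$. The norm $g:=\pi^{p^n}$ generates the ideal of $D$.
The set $D(k_n)$ is dense in $D$.

Let $z\in D(k_n)$, with maximal ideal $\fm$ in $Y$. The map
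$\fm/\fm^2\to\Omega_{Y/k}\otimes k(z)$ has cokernel $\Omega_{k_n/k}$, so its
kernel has dimension at most $1$. Also $g\notin\fm^2$. Choose a
hyperplane of $\fm/\fm^2$ which does not contain $g$ and meets this kernel
trivially. Lifting a basis of it, we cut out a smooth curve $Y_z$ through
$z$, on which $g$ is a uniformizer. Then $\pi$ is a uniformizer on
$(Y_z)_{k_n}$. By Lemma \ref{lem:local}, there is a unique
$x_z\in X_n(G)$ such that the restriction of $f-x_z\circ\pi$ to $Y_z$ is
defined at $z$. This implies the uniqueness of $\res_D(f)$.

We claim that the $x_z$ take finitely many values. For a character $\chi$
of $G$, write $\chi\circ f=ug^m$ with $u$ a unit on $Y$. Then
$\chi\circ x_z=m$ in $X(\bG_m)=\bZ$, for all $z$. On the other hand, some
power of $p$ maps $G$ to its maximal torus, so the characters of $G$
separate the elements of $X_0(G)$. As $X_0(G)$ has finite index in
$X(G)$, the claim follows.

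Hence $x_z=x$ for all $z$ in some dense subset of $D$. Suppose that
$f-x\circ\pi$ is not defined at the generic point of $D$. Then it pulls
back some regular function on $G$ to $a/g^m$, with $m>0$ and
$a|_D\neq0$. This function has a pole on $Y_z$ at $z$ whenever
$a(z)\neq0$, a contradiction.
\end{proof}

By uniqueness, $\res_D(f)$ is additive in $f$, functorial in $G$, and
independent of $\pi_D$. Since $G$ is affine, $f$ is a morphism if and only
if all its residues vanish. Parts (ii) and (iii) below are special cases
of \cite[Thms.~1.3, 1.4]{Ro2}.

\begin{corollary}\label{cor:affine}
Let $G\in\cW$.
\begin{enumerate}
\item[{\rm (i)}] Let $Y\subset\bA^N$ be open. Every morphism $f:Y\to G$
has the form $g+\psi\circ h$, where $g\in G(k)$, $h$ is a morphism from $Y$
to a quasi-trivial group $Q$, and $\psi:Q\to G$ is a homomorphism.
\item[{\rm (ii)}] If $Y,Y'$ are unirational, every morphism
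$f:Y\times Y'\to G$ satisfies
$f(y,y')+f(y_1,y_1')=f(y,y_1')+f(y_1,y')$.
\item[{\rm (iii)}] Every pointed morphism from a unirational group to $G$
is a homomorphism.
\end{enumerate}
\end{corollary}

\begin{proof}
(i) For each prime divisor $D\subset\bA^N\setminus Y$, let $\pi_D$ be a
polynomial over $k_D$ which defines $D_1$. Then
$f-\sum_D\res_D(f)\circ\pi_D$ extends to $\bA^N$, so it is constant.

(ii) We may assume that $Y$ and $Y'$ are open in affine spaces. Then each
$\pi_D$ in the proof of (i) depends only on $y$ or only on $y'$.

(iii) Apply (ii) to $f(y+y')$, with $y_1=y_1'=0$.
\end{proof}

\section{Birational properties of algebraic groups}
\label{sec:bir}

\subsection{Gauges}

For $G\in\cW$, we write $X(G)$ for $X(G_{k_s})$. By Proposition
\ref{prop:points} it is a gauge, and
$G(k_s)\cong X(G)\otimes k_s^\times$ as $\Gamma$-modules.

\begin{theorem}\label{thm:gauge}
The functor $X$ from $\cW$ to gauges has a left adjoint $\sG$. For any
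gauge $M$, the group $\sG(M)$ is separably unirational and
$X(\sG(M))=M$. For any $G\in\cW$, the canonical homomorphism
$\tilde G:=\sG(X(G))\to G$ is bijective on $k_s$-points. It is an
isomorphism if and only if $G$ is separably unirational.
\end{theorem}

\begin{proof}
We first construct $\sG$ when $k=k_s$. Call a gauge $F$ \emph{free} if it
is a direct sum of gauges $X(P_m)$, and let $\sG(F)$ be the corresponding
product of groups $P_m$. By \eqref{eqn:XP}, we have
$\Hom(X(P_m),M)=M_m$ for any gauge $M$. Hence
$\Hom(\sG(F),H)=\Hom(F,X(H))$ for all $H\in\cW$.

A gauge $F$ is free if and only if it is torsion-free and
\[ F_n=\{x\in F:\ p^nx\in F_0\}\quad\text{for all }n. \]
This follows from \eqref{eqn:XP} and the theory of elementary divisors,
applied to $F_0\subset F$. Therefore \emph{every subgroup $K$ of a free
gauge $F$ is free for the induced filtration}.

Moreover, if $F_0/K_0$ is torsion-free, then $\sG(K)\to\sG(F)$ is a closed
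immersion. Indeed, it is a closed immersion on the maximal torus. So its
kernel is unipotent, hence trivial by Lemma \ref{lem:qt} (iii).

Given $M$, choose a free gauge $F$ and a morphism $F\to M$ such that each
$F_n\to M_n$ is surjective. Let $K$ be the kernel. As $F_0/K_0=M_0$ is
torsion-free, we may set
\begin{equation}\label{eqn:pres}
\sG(M):=\sG(F)/\sG(K).
\end{equation}
By Lemma \ref{lem:qt}, this group lies in $\cW$, and
$X_n(\sG(M))=F_n/K_n=M_n$. A morphism $F\to X(H)$ which kills $K$ is the
same as a morphism $M\to X(H)$. Thus $\Hom(\sG(M),H)=\Hom(M,X(H))$, as
required. Also, $\sG(F)\to\sG(M)$ is smooth.

For arbitrary $k$, first forget the action of $\Gamma$ on $M$. Then
\eqref{eqn:pres} defines a $k$-group $G_0$ with trivial action of $\Gamma$
on its gauge, and $\Aut(G_0)=\Aut_{k_s}(G_0)=\Aut(M)$. Let $\sG(M)$ be the
twist of $G_0$ by the action $\Gamma\to\Aut(M)$. If a finite Galois
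extension $L/k$ splits this twist, then the trace makes $\sG(M)$ a
quotient of $R_{L/k}(G_{0,L})$ by a smooth subgroup. So $\sG(M)$ is the
quotient of a quasi-trivial group by a smooth subgroup, and is separably
unirational. The adjunction follows by taking $\Gamma$-invariants.

The map $\tilde G\to G$ induces an isomorphism of gauges, so it is
bijective on $k_s$-points. Now let $f:Y\to G$ be dominant and generically
smooth, with $Y$ open in an affine space. Write $f=g+\psi\circ h$ as in
Corollary \ref{cor:affine}. Then $\psi:Q\to G$ is smooth. It lifts to
$\tilde G$, since $Q=\sG(X(Q))$ and $X(\tilde G)=X(G)$. So $\tilde G\to G$
is smooth. Its kernel is smooth and has no non-zero $k_s$-point, hence is
trivial.
\end{proof}

\subsection{Rationality over a separably closed field}

\begin{theorem}\label{thm:rat}
Assume that $k=k_s$. Then every separably unirational algebraic group
$G$, commutative or not, is rational.
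\end{theorem}

\begin{proof}
First let $G\in\cW$. By Theorem \ref{thm:gauge}, $G=\sG(F)/\sG(K)$ as in
\eqref{eqn:pres}. Choose subgroups
\[ K=K^0\subset K^1\subset\cdots\subset K^s=F \]
with $K^1=K+F_0$ and $[K^{i+1}:K^i]=p$ for $i\geq1$. Give them the induced
filtrations. We obtain a chain of quasi-trivial subgroups $\sG(K^i)$ of
$\sG(F)$. Let $G_i:=\sG(F)/\sG(K^i)$.

The map $\sG(F)\to G_{i+1}$ has a rational section, by Lemma
\ref{lem:qt} (i). Hence so has $G_i\to G_{i+1}$. It follows that $G$ is
birational to the product of the groups
\[ \sG(K^{i+1})/\sG(K^i)=\sG(K^{i+1}/K^i). \]
For $i=0$, the quotient gauge is a lattice with constant filtration, and
the group is a split torus. For $i\geq1$, the quotient gauge has order
$p$, and the group is some $V_m$. Now $V_m=P_m/P_{m-1}$ is the Weil
restriction of an open subset of $\bP^{p-1}_{k_{m-1}}$, so it is rational.
Thus $G$ is rational.

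In general, we reduce to a Cartan subgroup as in the classical case. Let
$T$ be a maximal torus of $G$, and $Z$ its centralizer. By
\cite[2.1.8, 2.1.10]{CGP}, $G$ has an open subset isomorphic to
$U^-\times Z\times U^+$, where $U^\pm$ are split unipotent. The group $Z/T$
is unipotent, and $Z$ is birational to $T\times Z/T$. Let $W$ be the
quotient of $Z/T$ by its largest split subgroup, which is normal
\cite[B.3.4]{CGP}. Then $W$ contains no $\bG_a$, and $G$ is birational to
the product of $W$ and an affine space. So $W$ is separably unirational.

It remains to see that $W$ is commutative (this is also
\cite[Thm.~1.5]{Ro2}). Otherwise, let $W'\supset W''$ be the last two
non-trivial terms of its lower central series. They are unirational,
being generated by iterated commutators, and $W''\in\cW$. The commutator
map $W\times W'\to W''$ is trivial on both axes. By Corollary
\ref{cor:affine} (ii) it is trivial, a contradiction.
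\end{proof}

When $k$ is algebraically closed, the same reduction gives $W=0$. This
completes the proof of Theorem A (i).

\subsection{Flasque resolutions and stable birational equivalence}

A \emph{flasque resolution} of $G\in\cW$ is an exact sequence
\begin{equation}\label{eqn:flasque}
0\longrightarrow S\longrightarrow P\stackrel{\varphi}{\longrightarrow}G
\longrightarrow0
\end{equation}
with $P$ quasi-trivial and $S$ flasque. By Lemma \ref{lem:qt} (ii), $S$ is
flasque if and only if every homomorphism from a quasi-trivial group to
$G$ lifts to $P$. The formal arguments in this subsection follow those
of \cite{Vo,CTS} for tori.

\begin{proposition}\label{prop:flasque}
Every $G\in\cW$ has a flasque resolution, and $S_G:=S$ is unique up to
similarity. If $0\to Q\to E\to G\to0$ is exact with $Q$ quasi-trivial,
then $E\in\cW$ and $S_E$ is similar to $S_G$.
\end{proposition}

\begin{proof}
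Any finite extension of $k$ has the form $L\otimes_kk_n$ with $L/k$
separable. Let $\Delta\subset\Gamma$ be the Galois group of $k_s/L$. As
$R_{L/k}$ is also left adjoint to base change, we have
\[ \Hom(R_{L\otimes k_n/k}(\bG_m),G)=X_n(G)^\Delta. \]
So we need a map $P\to G$ such that $X_n(P)^\Delta\to X_n(G)^\Delta$ is
surjective for all $n$ and all open subgroups $\Delta$.

Choose $N$ with $X_N(G)=X(G)$, and let $\Gamma_0$ be the kernel of the
action of $\Gamma$ on $X(G)$. There are finitely many pairs $(n,\Delta)$
with $n\leq N$ and $\Delta\supset\Gamma_0$. Finite sets of generators of the
corresponding groups $X_n(G)^\Delta$ define a map $P\to G$ which has the
required property for these pairs. It has it for all pairs, as we may
replace $(n,\Delta)$ with $(\min(n,N),\Delta\Gamma_0)$. This map is
surjective by Proposition \ref{prop:points}.

Given a second resolution $0\to S'\to P'\to G\to0$, we have
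$P\times S'\cong P\times_GP'\cong P'\times S$.

Finally, $E$ is wound and birational to $G\times Q$, so $E\in\cW$. The group
$P\times_GE\cong P\times Q$ is quasi-trivial and maps onto $E$ with kernel
$S$.
\end{proof}

The next result plays the role of the lattice of units of an open subset
of a torus.

\begin{proposition}\label{prop:alb}
Let $G\in\cW$, and let $Y\subset G\times\bA^a$ be an open subset containing
the origin. There are an exact sequence $0\to Q\to E\to G\to0$ with $Q$
quasi-trivial, and a pointed morphism $h:Y\to E$ lifting the projection
to $G$, with the following property. Every pointed morphism $f:Y\to H$,
where $H\in\cW$, equals $\psi\circ h$ for a unique homomorphism
$\psi:E\to H$.
\end{proposition}

\begin{proof}
Let $\bar Y:=G\times\bA^a$ and $Q:=\prod_DQ_D$, where $D$ runs over the prime
divisors of $\bar Y$ contained in $\bar Y\setminus Y$. The residues of $f$
form a homomorphism $\res(f):Q\to H$. If it vanishes, then $f$ extends to
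$\bar Y$. By Corollary \ref{cor:affine} (iii), $f$ is then the composite of
the projection and a homomorphism $G\to H$.

Since $G_{\bar k}$ is the product of a torus and an affine space,
$\Pic(\bar Y_{\bar k})=0$. So each $D_1$ is the divisor of a function over
some finite extension $L_D$ of $k_D$. We normalize these functions to be
$1$ at the origin. They define a pointed morphism
\[ h':Y\longrightarrow Q':=\textstyle\prod_DR_{L_D/k}(\bG_m), \]
whose residue is the inclusion $Q\subset Q'$. The induced map from $Y$ to
$Q'/Q\in\cW$ has zero residue, so it comes from a homomorphism
$G\to Q'/Q$. Let $E:=G\times_{Q'/Q}Q'$, and let $h$ be given by the
projection and $h'$. Then $\res(h)$ is the inclusion of $Q$ in $E$.

Now let $x:=\res(f)$. Let $H'$ be the quotient of $E\times H$ by $Q$,
embedded via $q\mapsto(q,x(q))$. This is an extension of $G$ by $H$, and
$H'\in\cW$. The map $Y\to H'$ induced by $(h,f)$ has zero residue, so it
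comes from a homomorphism $\sigma:G\to H'$, which splits the extension.
For $e\in E$ with image $\bar e\in G$, set
$\psi(e):=\sigma(\bar e)-[(e,0)]\in H$. Then $\psi\circ h=f$.

For uniqueness, if $\psi\circ h=0$ then $\psi|_Q=\res(\psi\circ h)=0$. So
$\psi$ factors through $G$, and it vanishes because $Y\to G$ is dominant.
\end{proof}

\begin{theorem}\label{thm:stable}
For $G,H\in\cW$, the following conditions are equivalent:
\begin{enumerate}
\item[{\rm (i)}] $G$ and $H$ are stably birational.
\item[{\rm (ii)}] There are exact sequences $0\to Q\to E\to G\to0$ and
$0\to Q'\to E\to H\to0$, with the same $E$ and with $Q,Q'$ quasi-trivial.
\item[{\rm (iii)}] $S_G$ and $S_H$ are similar.
\end{enumerate}
Moreover, $G$ is retract rational if and only if $S_G$ is a direct factor
of a quasi-trivial group.
\end{theorem}

\begin{proof}
(i)$\Rightarrow$(ii) Let $Y$ be a common dense open subset of
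$G\times\bA^a$ and $H\times\bA^b$. It has a $k$-point, and after
translations we may assume that this point is the origin on both sides.
Proposition \ref{prop:alb} gives two groups with the same universal
property. They are isomorphic.

(ii)$\Rightarrow$(i) By Lemma \ref{lem:qt} (i), $E$ is birational to both
$G\times Q$ and $H\times Q'$.

(ii)$\Rightarrow$(iii) This is Proposition \ref{prop:flasque}.

(iii)$\Rightarrow$(ii) Adding quasi-trivial factors, we may assume that
$G=P/S$ and $H=P'/S$ with the same $S$. Take $E:=(P\times P')/S$.

For the last assertion, consider \eqref{eqn:flasque}. If $G$ is retract
rational, then $\varphi$ has a rational section by Corollary
\ref{cor:affine} (i). After a translation, this section is defined and
pointed on an open subset $Y\ni0$ of $G$. By Proposition \ref{prop:alb},
the corresponding map $E\to G$ lifts to a homomorphism $E\to P$. Hence
$E\times S\cong E\times_GP\cong P\times Q$. Conversely, if $S$ is a direct
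factor of a quasi-trivial group, then $H^1(k(G),S)=0$. So $\varphi$ has a
rational section, and $G$ is retract rational.
\end{proof}

\begin{example}\label{ex:moduli}
Assume that $k=k_s$ and $p\geq3$. The kernel $B$ of $C$ has dimension
$p-1$ over $k^p$. For each $k^p$-subspace $0\subsetneq W\subsetneq B$, let
\[ N_W:=\Ker(W^{[2]}\to W^{[1]}),\qquad G_W:=V_2/N_W. \]
Here $N_W$ is a subgroup of $V_2$ by \eqref{eqn:V}. It lies in the kernel
of the map $V_2\to V_1$ induced by $\Omega^{[2]}\to\Omega^{[1]}$. We claim that
\emph{the unirational groups $G_W$ are not separably unirational, and are
pairwise not stably birational.}

If $W'$ is a complement of $W$ in $\Omega$, then
$G_W\subset W^{[1]}\times W'^{[2]}$. So $G_W\to V_1$ is bijective on $k$-points.
Hence $G_W\in\cW$ and $X(G_W)=\bZ/p\bZ$. We have $X_1(G_W)=0$, for otherwise
$V_1$ would map onto $G_W$, while
\[ \dim G_W=(p-1)(p-\dim_{k^p}W)>p-1=\dim V_1. \]
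Thus $\tilde G_W=V_2$, and $G_W$ is not separably unirational. Also,
$P_2\to G_W$ is a flasque resolution. Its kernel $S_W$ is an extension of
$N_W$ by $P_1$.

As $S_W/\bG_m$ is unipotent, every homomorphism $S_W\to P_2$ is a power
map $s\mapsto s^c$, by Lemma \ref{lem:qt} (iii). Suppose that it factors
through a homomorphism from a quasi-trivial group to $S_W$. Then its image
lies in $P_1$, because $N_W(k)=0$. So $c$ kills $N_W$, and $p$ divides $c$.

Now suppose that $S_W\times Q\cong S_{W_1}\times Q'$. The identity of $S_W$
is the sum of a map through $S_{W_1}$ and a map through $Q'$. So there are
power maps $S_W\to S_{W_1}\to S_W$ with exponents prime to $p$. It follows
that $N_W=N_{W_1}$. Taking Lie algebras gives $W=W_1$, and the claim follows
from Theorem \ref{thm:stable}.
\end{example}

\subsection{$R$-equivalence}
\label{subsec:R}

Recall that $R$-equivalence on $G(F)$ is generated by the relations
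$f(0)\sim f(1)$, where $f$ is a rational map from $\bA^1_F$ to $G_F$ defined
at $0$ and $1$.

\begin{theorem}\label{thm:R}
Let $G\in\cW$, with flasque resolution \eqref{eqn:flasque}. For any
separable extension $F/k$, we have
\[ G(F)/R=G(F)/\varphi(P(F))\cong H^1(F,S). \]
Moreover, $G(k)/R\cong H^1(k,T)$ for some flasque $k$-torus $T$. This group
is finite if $k$ is local or global.
\end{theorem}

\begin{proof}
All points of $P(F)$ are $R$-equivalent, and $H^1(F,P)=0$. So for the first
assertion, it suffices to show that $f(1)-f(0)\in\varphi(P(F))$ for $f$ as
above. We may assume that $F$ is the function field of a smooth variety
$Z$, and view $f$ as a rational map on $Z\times\bA^1$.

The points of $\bA^1_F$ where $f$ is not defined correspond to prime
divisors $D$ of $Z\times\bA^1$. Since $F\otimes_kk_D$ is a product of fields,
each $D$ has an equation $\pi_D\in(F\otimes_kk_D)[y]$ which is invertible
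outside $D$. Then $f-\sum_D\res_D(f)\circ\pi_D$ is defined on all of
$\bA^1_F$. It is constant, as $G_F$ is wound. Each $\res_D(f)$ lifts to $P$,
and the first assertion follows.

Let $K$ be the kernel of $X(P)\to X(G)$, and $T$ the torus with cocharacter
lattice $K$. The module $X(P)$ is a permutation module, and
$X(P)^\Delta\to X(G)^\Delta$ is surjective for every open subgroup
$\Delta\subset\Gamma$. So $H^1(\Delta,K)=0$ for all such $\Delta$, which means
that $T$ is flasque in the sense of \cite{CTS}.

The torsion of $X(G)$ is a $p$-group, and $k_s^\times$ has no $p$-torsion. By
Proposition \ref{prop:points}, we thus have an exact sequence of
$\Gamma$-modules
\[ 0\longrightarrow T(k_s)\longrightarrow P(k_s)\longrightarrow G(k_s)
\longrightarrow0. \]
Hence $G(k)/\varphi(P(k))\cong H^1(k,T)$. The latter group is finite for any
torus over a local field, and for any flasque torus over a global field
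(see \cite{CTS}).
\end{proof}

\begin{remark}
Over a global field of characteristic $p$, the group $G(k)/R$ is in fact
finite for every smooth connected affine $G\in\cC$. Indeed, let $G'$ be the
largest unirational subgroup of $G$. Extensions of unirational groups are
unirational over such a field \cite[Thm.~2.4]{Ro3}. So $G/G'$ has no
non-zero unirational subgroup, and it has finitely many $k$-points by
\cite[\S 1.2]{OS}. Now apply Theorem \ref{thm:R} to the wound quotient of
$G'$.
\end{remark}

\subsection{Higher degree of imperfection}

We now assume that $k$ is separably closed and $[k:k^p]>p$. Choose
$t_1,t_2\in k$ such that $dt_1,dt_2$ are linearly independent. Let
\[ A:=\begin{cases}\{t_1,t_2\}&\text{if $p$ is odd,}\\
\{t_1,t_1+1,t_2,t_2+1\}&\text{if $p=2$,}\end{cases}\qquad
V:=\prod_{a\in A}R_{k(a^{1/p})/k}(\bG_m)/\bG_m. \]
The group $V$ is rational and unipotent. The point
$\sigma:=(a^{1/p})_{a\in A}\in V(k)$ has order $p$.

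\begin{theorem}\label{thm:counter}
The group $G:=V/\langle\sigma\rangle$ is separably unirational, but not
retract rational.
\end{theorem}

\begin{proof}
The map $V\to G$ is a connected \'etale cover of degree $p$. It suffices to
show that its pull-back under any morphism $Y\to G$ is trivial, where $Y$
is open in $\bP^N$.

Suppose not. We obtain a cyclic extension $K'$ of $K:=k(Y)$ of degree $p$,
a generator $\gamma$ of its Galois group, and a point of $V(K')$ on which
$\gamma$ acts as translation by $\sigma$. So for each $a\in A$, there are
$u\in K'(a^{1/p})^\times$ and $c\in K'^\times$ with $\gamma(u)=c\,a^{1/p}u$.
Iterating $p$ times gives $a=N_{K'/K}(c^{-1})$. Thus every $a\in A$ is a
norm from $K'$.

As $\bP^N$ is simply connected, purity of the branch locus shows that
$K'/K$ is ramified along some prime divisor of $\bP^N$. Let $\cO$ be its
local ring, and $\cO'$ the integral closure of $\cO$ in $K'$. Then $\cO'$ is a
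discrete valuation ring; denote its maximal ideal by $\fm$ and its
residue field by $\kappa$. The automorphism $\gamma$ acts trivially on
$\kappa$. Having order $p$, it also acts trivially on the line $\fm/\fm^2$.
Hence $\delta(y):=\gamma(y)-y\in\fm/\fm^2$ depends only on $y\in\cO'$ modulo
$\fm$. Also $\gamma^i(y)\equiv y+i\delta(y)$, so that
\[ N_{K'/K}(y)\equiv y^p+\textstyle\binom p2y^{p-1}\delta(y)\pmod{\fm^2}. \]

We claim that $t_1$ and $t_2$ are $p$th powers modulo $\fm^2$. They are norms
of units, so this is clear if $p$ is odd. If $p=2$, write $t_i=N(y)$ and
$t_i+1=N(y')$. Then $y'\equiv y+1$ modulo $\fm$. Hence $y'^2\equiv y^2+1$
modulo $\fm^2$, and $\delta(y')=\delta(y)$. Subtracting the congruences for
$N(y)$ and $N(y')$ gives $\delta(y)=0$, which proves the claim.

It follows that $dt_1$ and $dt_2$ lie in the kernel of the map of absolute
differentials
\[ \Omega_{\cO}\otimes\kappa\longrightarrow\Omega_{\cO'}\otimes\kappa. \]
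They are linearly independent in the source, since $\cO$ is a local ring
of $\bP^N_k$. But $\cO'$ is generated over $\cO$ by one element, because
either the ramification index or the residue degree is $p$. So
$\cO'=\cO[\theta]$ is defined by one equation, and the above kernel has
dimension at most $1$. This is a contradiction.
\end{proof}

This proves Theorem A (ii), the last of the results stated in the
introduction.

\end{document}
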